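\documentclass[10pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\VV}{\mathcal V}
\newcommand{\Att}{\mathcal A}
\newcommand{\MM}{\mathcal M}
\newcommand{\md}{\operatorname{mod}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}

\begin{document}

\title[Typical parameters for every decaying measure]
{Statistical properties of quadratic critical orbits: typical parameters for every decaying measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\nu$ be any measure on the plane whose balls decay at a power rate $s>0$. We prove that for $\nu$-almost every $t$ in the Mandelbrot set, $z^2+t$ has a non-repelling cycle, is infinitely renormalizable, or is Collet-Eckmann with recurrence exponent at most $1/s$. Lebesgue measure on the real line and harmonic measure are two such measures. The same proof applies near postcritically finite rational maps, in families with one free critical point. There it shows that almost every non-renormalizable map is Collet-Eckmann, an almost everywhere form of the theorem of Rees.
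\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

We study the critical orbit in one-parameter holomorphic families, the basic example being $f_t(z)=z^2+t$. We ask what this orbit does when $t$ is chosen at random, and we look for an answer that does not depend on how the choice is made.

\subsection{Typical dynamics and the reference measure}

The program of Palis \cite{Pa} predicts that a typical dynamical system has a good statistical description. In dimension one such a description follows from expansion along the critical orbit. A critical point $c$ of $f$ is \emph{Collet-Eckmann} if
$$\liminf_{n\to\infty}\frac1n\log|Df^n(f(c))|>0,$$
and its \emph{recurrence exponent} is
$$\limsup_{n\to\infty}\frac{-\log\dist(f^n(c),c)}{\log n}.$$
A rational map is Collet-Eckmann if all critical points in its Julia set are, and it has no parabolic cycle.

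Avila and Moreira \cite{AM}, building on Lyubich's work \cite{L3,L5}, proved that for Lebesgue almost every real non-regular quadratic map the critical point is Collet-Eckmann, with recurrence exponent $1$. Two features of this theorem limit its reach. The reference measure is Lebesgue measure on a line. The maps are polynomials, so that chaotic parameters are visible only because the line is special.

\subsection{Earlier results}

Other measures have been treated one at a time. Avila and Moreira \cite{AM2} showed that the Collet-Eckmann theorem survives quasisymmetric reparametrizations of the real line. Graczyk and \'Swi\k{a}tek \cite{GS2} and Smirnov \cite{Sm} proved by different methods that almost every parameter for the harmonic measure of the Mandelbrot set $\MM$ is Collet-Eckmann. See \cite{JX} for bifurcation measures in other families. For area, the non-renormalizable part of $\partial\MM$ is null (Shishikura; see \cite[Appendix B]{AM3}). Unicritical polynomials of higher degree are studied in \cite{ALS}.

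For rational maps, chaos is visible to area. Rees \cite{Re} found a positive measure set of ergodic rational maps, and Aspenberg \cite{As} a positive measure set of Collet-Eckmann maps; see also \cite{AGMV}. These theorems select good parameters and say nothing about the discarded ones. In this respect they are the analogue of Jakobson's theorem \cite{J}, and not of \cite{AM}.

\subsection{Statements of the results}

A Radon measure $\nu$ on an open subset of $\C$ is \emph{$s$-decaying} if
\begin{equation}\label{decay}
\nu(B(x,\epsilon r))\le C\epsilon^s\,\nu(B(x,r)),\qquad 0<\epsilon\le1,\quad 0<r\le r_0,
\end{equation}
for $x$ in its support, with $C$ and $r_0$ uniform on compact sets. No doubling condition is required. Conditions of this type are familiar from Diophantine approximation on fractals \cite{KLW}.

\begin{thmA}
Let $\nu$ be $s$-decaying for some $s>0$. For $\nu$-almost every $t\in\MM$, the map $z^2+t$ has a non-repelling cycle, is infinitely renormalizable, or is Collet-Eckmann.
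\end{thmA}

\begin{thmB}
For $\nu$-almost every Collet-Eckmann parameter $t\in\MM$, the recurrence exponent of the critical point is at most $1/s$.
\end{thmB}

Length on a $C^1$ arc is $1$-decaying, so both theorems hold for length on any rectifiable curve. On the real line, together with \cite{L5}, they give the Collet-Eckmann theorem of \cite{AM} and its upper bound for recurrence. The lower bound in \cite{AM} shows that $1/s$ cannot be improved in general. The harmonic measure of $\MM$ is $1/2$-decaying, by Beurling's estimate. Every Ahlfors regular measure of dimension $s$ is $s$-decaying, so the theorems also describe a random point of any self-similar Cantor set with separated pieces.

A uniformly perfect compact set carries a doubling measure \cite{VK}, and that measure is decaying. Hence \emph{the parameters in $\MM$ which belong to none of the three classes of Theorem A contain no uniformly perfect compact set}. The second class cannot be omitted, since there are Cantor sets of bounded geometry consisting of infinitely renormalizable parameters \cite{L4}.

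\subsection{Rational maps}

Let $f_t$ be a holomorphic family of rational maps, defined for $t$ near $0\in\C$, whose distinct critical points $c_0(t),\dots,c_q(t)$ depend holomorphically on $t$. We call $f_t$ \emph{renormalizable} if an iterate has a quadratic-like restriction around $c_0$ with connected Julia set.

\begin{thmC}
Suppose that the critical points of $f_0$ are strictly preperiodic, and that none of them is in the postcritical set. Suppose that $c_1,\dots,c_q$ remain preperiodic for all $t$, while $c_0$ is simple and does not. Then $0$ has a neighborhood in which, for every $s$-decaying measure $\nu$, almost every $f_t$ is either renormalizable or Collet-Eckmann. In the second case the recurrence exponent of $c_0$ is almost surely at most $1/s$.
\end{thmC}

Take $\nu$ to be area. Then almost every non-renormalizable map in this neighborhood has the whole sphere as its Julia set and has an exponentially mixing absolutely continuous invariant probability \cite{PRL}. Its recurrence exponent is at most $1/2$. Thus renormalization is the only observable alternative to the behavior found by Rees. The closest earlier statement that I know is the theorem of Colli and Pinheiro \cite{CP} on real unimodal families near a Misiurewicz parameter.

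\subsection{The method, and what is left open}

A general decaying measure may concentrate on orbits with extremely long return times. The statistics of return times, on which \cite{AM} rests, is therefore unavailable. We control only the depths of the returns, at a single level of the principal nest, and all our probability estimates come from moduli of annuli.

The main external input is the growth of principal moduli, due to Lyubich \cite{L2} and to Graczyk and \'Swi\k{a}tek \cite{GS1}. Parapuzzles and their winding numbers come from Yoccoz and Lyubich \cite{H,L3}. Using phase bounds that hold throughout a parapuzzle piece is an idea of \cite{ALS}. Our counting argument is related to those of Tsujii \cite{T} and of Przytycki and Rohde \cite{PR}.

The main problem left by \cite{AM}, the conjecture of Palis for several independent critical points, is not settled here. We use throughout that there is one free critical point and that it is simple. We also prove nothing about infinitely renormalizable parameters, and Theorem C is local.

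\section{General definitions}

The letters $c,C$ denote positive constants which may change from line to line. Derivatives are measured in the spherical metric unless we say otherwise.

\subsection{Disks and moduli}

A \emph{disk} is a hyperbolic simply connected domain in the sphere, and $\rho_A$ is the hyperbolic density of the disk $A$. The annulus $\{1<|z|<e^m\}$ has modulus $m$. If $B\Subset A$ is connected, $\md(A,B)$ is the supremum of the moduli of annuli in $A\setminus\overline B$ which surround $B$. This quantity is superadditive along nested disks. We use three standard facts.

\smallskip
\noindent(M1) Let $\md(A,B)\ge m>0$ and $x\in B$. A Riemann map $A\to\D$ vanishing at $x$ is bounded by $4e^{-m}$ on $B$. If $B$ is a disk, then $\rho_B\ge\kappa\rho_A$ on $B$, with $\kappa=\kappa(m)>1$ and $\kappa\ge e^m/4$. If $A\subset\C$ and $m\ge3$, then $B\subset B(x,Ce^{-m}\dist(x,\partial A))$.

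\noindent(M2) Let $X:A'\to A$ be a proper $K$-quasiregular map of degree $D$ between disks. If $B'$ is a component of $X^{-1}(B)$, then $\md(A',B')\ge\md(A,B)/(KD)$.

\noindent(M3) If $X:A\to\D$ is $K$-quasiregular and $\md(A,B)\ge m$, then $\diam X(B)\le Ce^{-m/K}$.

\subsection{Holomorphic motions}

A holomorphic motion over a disk extends to a holomorphic motion $H$ of the sphere \cite{Sl}. The dilatation of $H_t$ is bounded in terms of the hyperbolic distance from $t$ to the base point, and it tends to $1$ with that distance. If $\phi$ is holomorphic, then $t\mapsto H_t^{-1}(\phi(t))$ is constant or locally quasiregular, and its dilatation at $t$ is at most that of $H_t$ \cite{DH,L3}.

\subsection{Decaying measures}

A decaying measure has no atoms. We use (\ref{decay}) only through this fact and the next lemma.

\begin{lemma}\label{small}
Let $\Delta$ be a disk in a fixed compact subset of the domain of $\nu$. Let $X:\Delta\to\D$ be proper and $K$-quasiregular of degree $D$. Then
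$$\nu\{|X|\le e^{-y}\}\le CD\,e^{-sy/(KD)}\,\nu(\Delta),$$
where $C$ depends only on $\nu$ and the compact set.
\end{lemma}

\begin{proof}
We may assume $y\ge3KD$. The set has at most $D$ components, and each has modulus at least $y/(KD)$ in $\Delta$ by (M2). If a component meets the support of $\nu$ at $x$, apply (M1) and then (\ref{decay}) with $r=\min\{r_0,\dist(x,\partial\Delta)\}$.
\end{proof}

\section{Puzzles}

\subsection{Admissible families}

Let $f_t$ be a holomorphic family of rational maps over a round disk $\Lambda\subset\C$, with a simple critical point at $0$. Put $\xi_n(t)=f_t^n(0)$ and $v=\xi_1$. We often drop $t$ from the notation. The family is \emph{admissible} if the following hold.

\smallskip
\noindent(A1) There are disjoint disks $\hat V_0,\dots,\hat V_q$, with $\hat V_0$ bounded in $\C$, and disks $V_i(t)\Subset\hat V_i$ whose boundaries move holomorphically over $\Lambda$. Each $\hat V_i$ contains exactly one critical point $c_i(t)$. This point lies in $V_i(t)$ and is holomorphic in $t$, and $c_0=0$. Put $\VV=\bigcup V_i$. For $n\ge1$, the set $f^n(\partial\VV)$ and the points $f^n(c')$, for all critical points $c'\ne0$, avoid $\bigcup\hat V_i$.

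\noindent(A2) There is a forward invariant open set $\Att$, possibly empty, which is disjoint from $\bigcup\hat V_i$ and contained in attracting basins. For each $t$ there are $c>0$ and $\lambda>1$ such that $|Df^m(z)|\ge c\lambda^m$ whenever $z,\dots,f^{m-1}(z)$ avoid $\VV\cup\Att$.

\subsection{The principal nest}

A \emph{piece} of \emph{order} $n$ is a component $P$ of $f^{-n}(\VV)$. Its \emph{depth} is the number of $j\in[0,n]$ with $f^j(P)\subset\VV$. By (A1), a piece is compactly contained in every piece of smaller order that it meets. A piece of positive order contains no critical point other than $0$. Hence all pieces are disks, and $f$ has degree $1$ or $2$ on each piece of positive order.

Put $V^{-1}=\hat V_0$ and $V^0=V_0$. If $0$ returns to $V^k$, let $V^{k+1}$ be the domain of the first return map to $V^k$ which contains $0$. The level $k$ is \emph{central} if the first return of $0$ to $V^k$ lies in $V^{k+1}$. There are three possibilities.
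\begin{enumerate}
\item The nest is finite.
\item All but finitely many levels are central. Then the return map $V^{k+1}\to V^k$ is quadratic-like with connected Julia set for large $k$.
\item There are infinitely many non-central levels. We then say that $t$ is of \emph{Yoccoz type}.
\end{enumerate}

For $k\ge0$ the forward images of $\partial V^k$ avoid $V^{k-1}$. Thus no pullback of $V^{k-1}$ of positive order meets $\partial V^k$. This gives the following \emph{collar property}. Let $x\in V^k$ return to $V^k$, and pull $V^{k-1}$ back along the orbit of $x$ from its first return.

\smallskip
\noindent(C) The pullback $W$ containing $f(x)$ is mapped conformally onto $V^{k-1}$. The pullback containing $x$ lies in $V^k$ and has degree at most $2$ over $W$. In particular $W\subset f(V^k)$.
\smallskip

By (M2), every return domain $U$ of $V^k$ satisfies
\begin{equation}\label{collar}
\md(V^k,U)\ge\tfrac12\md(V^{k-1},V^k).
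\end{equation}
Property (C) and (\ref{collar}) also hold for the return map to $\VV$, with $\bigcup\hat V_i$ as the collar. If $x\in V_i$ with $i\ge1$, the pullback containing $x$ is then conformal.

The first return map to $V^0$ has one branch of degree $2$, and its other branches are conformal. The following theorem on such maps is \cite[Theorem III]{L2}. See also \cite[Theorem 1.2]{GS1}, where the nest is allowed to be finite.

\begin{thm}[Growth of moduli]\label{growth}
For every $\mu>0$ there is $b>0$ with the following property. Suppose that $\md(V^0,U)\ge\mu$ for all return domains $U$, that $V^{k+1}$ is defined, and that the level $k-1$ is the $j$-th non-central level. Then $\md(V^k,V^{k+1})\ge bj$.
\end{thm}

Only finitely many return domains are involved in this statement. The sources use Jordan disks, and the general case follows by exhausting $V^0$ by Jordan disks.

\subsection{Expansion away from the critical point}

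\begin{lemma}\label{expand}
Fix $t$ and $k\ge0$ such that $V^k$ is defined. There are $c,a>0$ and $\lambda>1$ such that, if $z,\dots,f^{m-1}(z)$ avoid $V^k\cup\Att$, then
$$|Df^m(z)|\ge c\,\delta^a\lambda^m.$$
Here $\delta$ is the least of $1$ and the distances from these points to $c_1,\dots,c_q$. If $f^m(z)\in V^0$, the factor $\delta^a$ can be omitted.
\end{lemma}

\begin{proof}
We use induction on $k$. Let $Z=\VV$ if $k=0$ and $Z=V^{k-1}$ otherwise, and let $R$ be the first return map to $Z$. Cut the orbit at its visits to $Z$. The part before the first visit is covered by (A2) or by induction. So is the part after the last visit $x$, except for the factor $|Df(x)|$. This factor is at least $c\delta^a$ if $k=0$ and at least $c$ if $k\ge1$. If $k=0$ and $f^m(z)\in V^0$, this last part is empty. It remains to show that a block of $N$ complete returns, of total time $T$, has derivative at least $c\lambda^T$.

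Consider one of these returns, starting at $x$ and taking time $r$. Then $A=|Df^{r-1}(f(x))|\ge c\lambda^r$. By (C) and the Koebe theorem, $W$ contains the ball of radius $c/A$ about $f(x)$. If $k\ge1$, then $|Df(x)|\ge c$. If $k=0$, then $x\in V_i$ with $i\ge1$ and $f(c_i)\notin W$. Hence $|Df(x)|\ge cA^{-1+1/\ell}$, where $\ell$ is the largest order of a critical point. In both cases $|DR(x)|\ge c\lambda^{r/\ell}$. The block therefore has derivative at least $c^N\lambda^{T/\ell}$.

The pullback of $W$ containing $x$ lies in $Z$ and contains a ball of radius $c/|DR(x)|$ about $x$. Thus $\rho_Z(x)\le C|DR(x)|$. The return domain of $x$ is mapped conformally onto a component of $Z$. By (\ref{collar}) and (M1), $R$ expands $\rho_Z$ at $x$ by a definite factor $\kappa>1$. Using the second fact for the first $N-1$ returns and the first fact for the last one, we see that the block has derivative at least $c\kappa^N$. A weighted geometric mean of the two lower bounds proves the claim.
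\end{proof}

\section{The Phase-Parameter relation}

\subsection{Parapuzzle pieces}

A \emph{parapuzzle piece} of order $n\ge1$ is a component $\Delta$ of $\{t\in\Lambda:\xi_n(t)\in\VV(t)\}$. By (A1), $\xi_j\notin\partial\VV$ on $\overline\Delta\cap\Lambda$ for $j<n$. Hence a parapuzzle piece, together with its closure in $\Lambda$, lies in every parapuzzle piece of smaller order that it meets.

The number $N$ of visits of $\xi_1,\dots,\xi_n$ to $\VV$ is constant on $\Delta$, and is called its depth. The \emph{children} of $\Delta$ are the parapuzzle pieces of depth $N+1$ inside it. We let $P(t)$ be the piece of order $n-1$ containing $v(t)$, and call $\Delta$ the parapuzzle piece of $P$. We say that $\Delta$ is \emph{proper} if it is a disk compactly contained in $\Lambda$.

\begin{lemma}\label{motion}
Over a proper parapuzzle piece of depth $N$, the boundaries of all pieces of depth at most $N+1$ move holomorphically, and the motion commutes with the dynamics.
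\end{lemma}

\begin{proof}
A point of such a boundary lands on $\partial\VV$ after at most $N$ visits to $\VV$, and never returns. Continue it by pulling back the motion of $\partial\VV$. The number of visits does not change, by (A1). The only possible obstruction is that the orbit passes through $0$. Then $v$ would visit $\VV$ at most $N-1$ times, which is false. Distinct points remain distinct because the landing time on $\partial\VV$ is unique. By the argument principle the continued boundaries bound pieces, which are mapped onto components of $\VV$ with unchanged degrees.
\end{proof}

We call these motions \emph{equivariant}. If $Q$ is such a moving piece, of order $m$, and $j+m\le n$, then the relation $\xi_j\in Q$ holds either everywhere or nowhere on $\Delta$.

\subsection{Valency}

Let $h$ be a holomorphic motion of the sphere over $\Lambda$ which extends the motion of $\partial\VV$ and of the $c_i$. If $\Delta$ is proper of order $n$, then $X_\Delta(t)=h_t^{-1}(\xi_n(t))$ is a proper quasiregular map from $\Delta$ onto a component of $\VV$ (taken at the base point). The \emph{valency} of $\Delta$ is
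$$w(\Delta)=\frac{\deg X_\Delta}{\deg(f^{n-1}|P)}.$$

\begin{lemma}\label{degree}
Let $\Delta$ be proper and let $Z=f^j(P)$, where $0\le j<n$. Let $H$ be a holomorphic motion of the sphere, over a disk containing $\overline\Delta$, which is equivariant on $\partial Z$. Then $t\mapsto H_t^{-1}(\xi_{j+1}(t))$ maps $\Delta$ properly onto $Z$, with degree $w(\Delta)\deg(f^j|P)$.
\end{lemma}

\begin{proof}
This map sends $\Delta$ into $Z$ and $\partial\Delta$ into $\partial Z$. On $\partial\Delta$, the map $X_\Delta$ equals this map followed by a fixed branched covering of degree $\deg(f^{n-1-j}|Z)$. The topological degree depends only on the boundary values.
\end{proof}

\begin{lemma}\label{position}
Let $\Delta$ be proper. For $t\in\Delta$ let $Q_1(t),\dots,Q_l(t)\subset P(t)$ be disks with disjoint closures, whose boundaries move holomorphically. Suppose that the sets $h_t^{-1}(f_t^{n-1}(Q_j(t)))$ stay in a compact subset of $\VV$. Then there is an extension $H$ of this motion such that $\chi(t)=H_t^{-1}(v(t))$ has the following properties.
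\begin{enumerate}
\item The components of $\chi^{-1}(Q_j)$ are disks compactly contained in $\Delta$. They are mapped properly onto $Q_j$, with total degree $w(\Delta)$.
\item Counted with multiplicity, $\chi$ has at most $w(\Delta)-1$ branch points over $\bigcup Q_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $V_i=f^{n-1}(P)$. Choose a Jordan disk $B\Subset V_i$ so large that, for all $t\in\Delta$, the disk $h_t(B)$ contains the closures of the sets $f^{n-1}(Q_j(t))$ and all points $\xi_m(t)$, $m<n$, which lie in $V_i(t)$. This is possible because these points avoid $\partial\VV$ on $\overline\Delta$. They include the critical values of $f^{n-1}|P$. Hence $P'(t)=P(t)\cap f^{-(n-1)}(h_t(B))$ is a disk whose boundary moves holomorphically.

Let $H$ extend the motions of $\partial P$, $\partial P'$ and the $\partial Q_j$. Then $\chi^{-1}(P')=X_\Delta^{-1}(B)\Subset\Delta$. On the boundary of this set, $X_\Delta$ equals $\chi$ followed by a fixed branched covering $P'\to B$ of degree $\deg(f^{n-1}|P)$. So $\chi$ has total degree $w(\Delta)$ over $P'$. Since $\chi$ is quasiregular from the disk $\Delta$ into the disk $P$, the maximum principle shows that components of preimages of disks are disks. This proves (1), and (2) follows from the Riemann-Hurwitz formula.
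\end{proof}

\begin{cor}\label{valency}
A child $\Delta'$ of a proper piece $\Delta$ is proper, and $w(\Delta')\le w(\Delta)$. Valencies are positive integers. If $w(\Delta)\ge2$, then at most one child has valency $w(\Delta)$.
\end{cor}

\begin{proof}
Let $Q$ be the phase piece of $\Delta'$. It moves over $\Delta$ by Lemma \ref{motion}. Its image $f^{n-1}(Q)$ is a return domain of $\VV$, with some return time $r$. It therefore lies in $\overline\VV\cap f^{-r}(\overline\VV)$, which avoids $\partial\VV$ for all $t\in\overline\Delta$. So Lemma \ref{position} applies, and $\Delta'$ is a component of $\chi^{-1}(Q)$. By Lemma \ref{degree} with $j=0$, the degree of $\chi$ on $\Delta'$ is $w(\Delta')$. Two children of valency $w(\Delta)$ would contain $2w(\Delta)-2$ branch points, which is too many if $w(\Delta)\ge2$.
\end{proof}

\subsection{Deep levels}

From now on we fix a proper piece $\Delta_0$. All parapuzzle pieces inside it are proper and have valency at most $w_0=w(\Delta_0)$.

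Let $t_0\in\Delta_0$ be of Yoccoz type, and let $k$ be large with level $k-1$ non-central. Put $Y^+=V^k$ and $Y=V^{k+1}$. Let $n_1$ be the first return time of $0$ to $Y$. Pull back $Y\subset Y^+$ along the orbit from $\xi_{n_1}$ to $v$, and let $\Delta_1\subset\Delta^+$ be the parapuzzle pieces of the two pullbacks.

By (C), $\Delta^+$ lies in the parapuzzle piece of $f(Y)$. Over that piece the nest $V^0,\dots,V^{k+1}$ moves holomorphically, and the non-central levels below $k$ do not change. The disk $Y^+$ moves over the parapuzzle piece of $f(Y^+)$, which contains $\overline{\Delta^+}$.

\begin{prop}\label{deep}
As $k\to\infty$ along these levels, both $M_k=\inf_{t\in\Delta^+}\md(Y^+(t),Y(t))$ and $\md(\Delta^+,\Delta_1)$ tend to infinity.
\end{prop}

\begin{proof}
The first assertion follows from Theorem \ref{growth}, since the bound (\ref{collar}) at level $0$ is uniform on $\overline{\Delta_0}$.

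Let $b(t)\in\partial Y(t)$ be the continuation of a point of $\partial Y(t_0)$ of maximal absolute value. If $z(t)$ is the continuation of another boundary point, then $z/b$ omits $0$, $1$ and $\infty$ on $\Delta^+$. By Schottky's theorem there is an absolute constant $C_1>1$ such that $\overline{Y(t)}\subset B(0,C_1|b(t)|)$ on the hyperbolic unit ball of $\Delta^+$ about $t_0$.

Consider the holomorphic function $\phi=\xi_{n_1}/b$ on $\Delta^+$. We have $|\phi(t_0)|\le1$. The pullback of $Y^+$ to $v$ is conformal by (C). So Lemma \ref{degree}, applied with a motion that fixes $0$, shows that $\phi$ has at most $w_0$ zeros. When $t$ tends to $\partial\Delta^+$, the point $\xi_{n_1}(t)$ approaches $\partial Y^+(t)$. By (M1), $|\phi|>R=ce^{M_k}$ near $\partial\Delta^+$.

Let $\Omega$ and $\Omega'$ be the components containing $t_0$ of $\{|\phi|<R\}$ and $\{|\phi|<C_1\}$. Then $\phi:\Omega\to B(0,R)$ is proper of degree at most $w_0$, so
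$$\md(\Delta^+,\Omega')\ge w_0^{-1}\log(R/C_1)\longrightarrow\infty.$$
For large $k$ the set $\overline{\Omega'}$ therefore lies in the hyperbolic unit ball about $t_0$. Hence $\xi_{n_1}\notin Y$ on $\partial\Omega'$, and $\Delta_1\subset\Omega'$.
\end{proof}

We call $\Delta_1$, together with $Y$ and $Y^+$, an \emph{$M$-piece} if the following hold.
\begin{enumerate}
\item $w(\Delta_1)=1$, and $\md(Y^+,Y)\ge M$ throughout $\Delta_1$.
\item There is a holomorphic motion $H$ of the sphere, over a disk containing $\overline{\Delta_1}$ and with base point in $\Delta_1$, which fixes $0$, is equivariant on $\partial Y\cup\partial Y^+$, and has dilatation at most $K=1+1/M$ on $\Delta_1$.
\end{enumerate}

\begin{cor}\label{cover}
All but countably many parameters of Yoccoz type in $\Delta_0$ belong to $M$-pieces for every $M$.
\end{cor}

\begin{proof}
By Proposition \ref{deep}, the parapuzzle pieces containing such a parameter shrink to it. Their valencies are eventually constant. By Corollary \ref{valency}, each piece starts at most one nested sequence of constant valency at least $2$. So the eventual valency is $1$, with countably many exceptions. Now take $k$ large and extend the motion of $\{0\}\cup\partial Y\cup\partial Y^+$ over $\Delta^+$.
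\end{proof}

\section{Statistics of returns}

In this section we fix an $M$-piece $\Delta_1$, with $M$ large. In particular $K\le1.1$.

\subsection{Returns and their depths}

For $t\in\Delta_1$ let $n_1<n_2<\cdots$ be the positive times at which the orbit of $0$ visits $Y$, and put $x_N=\xi_{n_N}$. Let $P_N$ be the pullback of $Y$ along the orbit from $x_N$ to $v$. Let $D_N$ be its degree over $Y$, let $\Delta_N$ be its parapuzzle piece, and let $C_N$ be the component of $f^{-1}(P_N)$ containing $0$. For fixed $N$, distinct pieces $\Delta_N$ are disjoint.

Let $\zeta_t:Y(t)\to\D$ be a Riemann map with $\zeta_t(0)=0$, and let $\zeta$ be the one at the base point of $H$. Put
$$X_N(t)=\zeta(H_t^{-1}(x_N)),\qquad d_N=-\log|X_N|,\qquad u_N=\lfloor10d_N/M\rfloor,$$
and put $G_N=-\log|\zeta_t(x_N)|$. The quasiconformal Schwarz lemma gives
\begin{equation}\label{green}
G_N\le K(d_N+\log4).
\end{equation}

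\begin{lemma}\label{moduli}
The map $X_N:\Delta_N\to\D$ is proper and $K$-quasiregular of degree $D_N$. Moreover
$$\md(\Delta_N,\Delta_{N+1})\ge\frac M{2KD_N},\qquad \md(C_N,C_{N+1})\ge\frac M{4D_N},\qquad \md(Y,C_1)\ge\frac M2.$$
\end{lemma}

\begin{proof}
All parapuzzle pieces inside $\Delta_1$ have valency $1$, so the first claim is Lemma \ref{degree}. Let $P^+$ be the pullback of $Y^+$ from $x_{N+1}$ to $v$. By (C), we have $P_{N+1}\subset P^+\subset P_N$, and $P^+$ has degree at most $2D_N$ over $Y^+$. Its parapuzzle piece lies in $\Delta_N$. By Lemma \ref{degree}, it is mapped onto $Y^+$ by a proper $K$-quasiregular map of the same degree, and $\Delta_{N+1}$ is a component of the preimage of $Y$. Now (M2) gives the first inequality. Pulling $P^+$ back to $0$ gives the second. The third is (\ref{collar}).
\end{proof}

\subsection{Overlaps}

The \emph{overlap} $\beta(N)$ is the largest $k\in[1,N-1]$ with $x_{N-k}\in C_k$. We put $\beta(N)=0$ if there is no such $k$. The numbers $\beta(j)$ and $D_j$, for $j\le N$, are constant on $\Delta_N$.

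The pullback of $Y$ from $x_N$ can contain $0$ only at a time $n_{N-k}$. This happens exactly when $x_{N-k}\in C_k$, and the pullback is then $C_k$, which has degree $2D_k$ over $Y$. Therefore
\begin{equation}\label{recursion}
D_N=1\ \text{ if }\beta(N)=0,\qquad D_N=2D_{\beta(N)}\ \text{ otherwise}.
\end{equation}
The critical values of $P_N\to Y$ are among $x_1,\dots,x_{\beta(N)}$. Since the $C_k$ decrease, we also have $\beta(N+j)\le\beta(N)+j$.

Say that $t$ is \emph{tame at time $N$} if, for all $j\le N$, we have $\beta(j)\le\sqrt j$, and $\beta(j)=0$ when $j\le3$. This property depends only on $\Delta_N$. Put $L(x)=\max\{1,\log_2x\}$, with $L(0)=1$.

\begin{lemma}\label{shadow}
Let $t$ be tame at time $N$. Then $D_j\le L(j)$ and $D_j\le2L(\beta(j))$ for $j\le N$. If $x_i\in C_k$ with $1\le k\le N+1$, then $k\le u_i^2$.
\end{lemma}

\begin{proof}
The bounds on $D_j$ follow by induction from (\ref{recursion}), because $2L(\sqrt j)=L(j)$ for $j\ge4$. By Lemma \ref{moduli} and (M1),
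$$G_i\ge\frac M2+\frac{(k-1)M}{4L(k)}-\log4.$$
By (\ref{green}), $u_i\ge3+2(k-1)/L(k)$. Since $L(k)\le2\sqrt k$, this is at least $\sqrt k$.
\end{proof}

\subsection{A large deviation estimate}

For integers $N,\ell\ge1$, let $A(N,\ell)$ be the set of $t\in\Delta_1$ which have at least $N$ returns, are tame at time $N$, and satisfy
$$\beta(N)\le\ell^4\qquad\text{and}\qquad u_N\ge\ell.$$
Put $\tau=100\ell^2$ and
$$p_\ell=C\,L(\ell)\exp\Big(-\frac{sM\ell}{200L(\ell)}\Big),$$
where $C$ is eight times the constant in Lemma \ref{small} for $\overline{\Delta_0}$.

\begin{lemma}\label{product}
If $N_1<\dots<N_k$ have gaps at least $\tau$, then
$$\nu\Big(\bigcap_{j=1}^kA(N_j,\ell)\Big)\le p_\ell^k\,\nu(\Delta_1).$$
\end{lemma}

\begin{proof}
Let $\Delta_N$ meet $A(N,\ell)$. Then $D_N\le8L(\ell)$. By Lemma \ref{small}, the set
$$E(\Delta_N)=\{t\in\Delta_N:|X_N|\le e^{-\ell M/20}\}$$
has measure at most $p_\ell\nu(\Delta_N)$. It contains $A(N,\ell)\cap\Delta_N$.

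Let $t\in A(N,\ell)\cap A(N',\ell)$ with $N'\ge N+\tau$. We claim that $\Delta_{N'}(t)\subset E(\Delta_N(t))$. For $N\le j<N+\tau$ we have $\beta(j)\le101\ell^4$, so $D_j\le14\ell$. Lemma \ref{moduli} gives
$$\md(\Delta_N,\Delta_{N'})\ge\frac{\tau M}{28K\ell}\ge3\ell M.$$
By (M3), the oscillation of $X_N$ on $\Delta_{N'}$ is at most $Ce^{-2\ell M}$. Since $|X_N(t)|\le e^{-\ell M/10}$, the claim follows.

Let $F_j$ be the union of the pieces $\Delta_{N_j}(t)$, as $t$ ranges over the intersection in the statement. By the claim, $\nu(F_{j+1})\le p_\ell\nu(F_j)$. The intersection itself has measure at most $p_\ell\nu(F_k)$.
\end{proof}

Call $t\in\Delta_1$ \emph{good} if it has infinitely many returns to $Y$, is tame at all times, and satisfies
\begin{equation}\label{good}
\#\{i\le N:u_i\ge\ell\}\le\frac N{4\ell^6}\qquad\text{for all }N,\ell\ge1.
\end{equation}

\begin{prop}\label{mostgood}
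The parameters in $\Delta_1$ which have infinitely many returns to $Y$ and are not good have measure at most $\eta(M)\nu(\Delta_1)$. Here $\eta(M)\to0$ as $M\to\infty$, and the function $\eta$ depends only on $\nu$ and $\Delta_0$.
\end{prop}

\begin{proof}
Consider the condition
\begin{equation}\label{fresh}
\#\{i\le N:t\in A(i,\ell)\}\le\frac N{8\ell^6}\qquad\text{for all }N,\ell\ge1.
\end{equation}
Suppose it fails for some $N$ and $\ell$. Among the times being counted, choose greedily a set with gaps at least $\tau$. If this set has $k$ elements, then $k\ge1$ and $N\le8k\tau\ell^6$. For given $k$ and $\ell$ there are at most $(8e\tau\ell^6)^k$ such sets. By Lemma \ref{product}, condition (\ref{fresh}) fails on a set of relative measure at most
$$\eta(M)=\sum_{\ell\ge1}\sum_{k\ge1}(800e\,\ell^8p_\ell)^k,$$
which tends to $0$ as $M\to\infty$.

Now let $t$ have infinitely many returns and satisfy (\ref{fresh}). We prove tameness and (\ref{good}) by induction on $N$. Assume both at time $N-1$. If $k=\beta(N)\ge1$, then Lemma \ref{shadow} gives $k\le u_{N-k}^2$, while (\ref{good}) gives $4u_{N-k}^6\le N-1$. Thus $N\ge5$ and $k\le\sqrt N$. So $t$ is tame at time $N$.

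Let $i\le N$ satisfy $u_i\ge\ell$ and $t\notin A(i,\ell)$. Then $\beta(i)>\ell^4$. By Lemma \ref{shadow}, the time $j=i-\beta(i)$ satisfies $u_j>\ell^2$ and $j<i\le j+u_j^2$. By the induction hypothesis, the number of such $i$ is at most
$$\sum_{j<N,\ u_j>\ell^2}u_j^2\ \le\ \sum_{m>\ell^2}m^2\,\frac N{4m^6}\ \le\ \frac N{12\ell^6}.$$
Adding (\ref{fresh}) gives (\ref{good}) at time $N$.
\end{proof}

\section{Hyperbolicity and recurrence}

\subsection{The other critical points}

This subsection is not needed for quadratic polynomials, where $q=0$.

\begin{lemma}\label{passive}
For $\nu$-almost every $t\in\Delta_0$ which has a finite principal nest or is good in some $M$-piece, the orbit of $0$ avoids $c_1,\dots,c_q$, and $\dist(\xi_n,c_i)\ge\exp(-n^{3/4})$ for all $i\ge1$ and all large $n$.
\end{lemma}

\begin{proof}
The parameters in $\Delta_0$ for which some $\xi_n$ equals some $c_i$ form a countable set, because the maps $X_\Delta$ have discrete fibers. Hence they are $\nu$-null.

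Consider the parapuzzle pieces $\Delta\subset\Delta_0$ of order $n$ with $\xi_n\in V_i$ and $\deg(f^{n-1}|P)\le\sqrt n$. They are disjoint, and $\deg X_\Delta\le w_0\sqrt n$. The motion $h$ is uniformly quasiconformal, and so uniformly bi-H\"older, over $\overline{\Delta_0}$. By Lemma \ref{small}, the parameters in these pieces with $\dist(\xi_n,c_i)<\exp(-n^{3/4})$ have measure at most $C\sqrt n\exp(-cn^{1/4})$. This is summable. By the Borel-Cantelli lemma, it is enough to check that $\deg(f^{n-1}|P)=O(\log n)$ for each $t$ in the statement.

Let $Y$ be the last piece of the nest in the first case, and the disk of the $M$-piece in the second. Let $a$ be its order. Pull $V_i$ back along the orbit from $\xi_n$. At a time $j\le n-a$, a pullback which meets $Y$ is contained in $Y$. In the first case, therefore, none of these pullbacks contains $0$, and the degree is at most $2^a$. In the second case let $n_N$ be the last return time with $n_N\le n-a$. The degree is then at most $2^{a+1}D_N\le2^{a+1}L(n)$.
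\end{proof}

\subsection{Exponential growth}

\begin{prop}\label{CE}
Let $t$ be good and satisfy the conclusion of Lemma \ref{passive}. Then $0$ is Collet-Eckmann.
\end{prop}

\begin{proof}
Constants in this proof may depend on $t$. By (\ref{good}) we have $\sum_{i\le N}u_i\le N/2$ and $u_N\le N^{1/6}$. Hence, by (\ref{green}),
\begin{equation}\label{sum}
\sum_{i\le N}G_i\le\frac{MN}4,\qquad G_N=O(N^{1/6}).
\end{equation}
Let $R$ be the first return map to $Y$. In uniformizing coordinates, $f:Y\to f(Y)$ is $z\mapsto z^2$. Its hyperbolic derivative at $x_i$ is therefore at least $e^{-G_i}$. By (C), the rest of the return maps a disk $W\subset f(Y)$ conformally onto $Y^+$. So the derivative of $R$ at $x_i$, from $\rho_Y$ to $\rho_{Y^+}$, is at least $e^{-G_i}$. By (M1), its derivative from $\rho_Y$ to $\rho_Y$ is at least $e^{M-G_i}/4$.

Use the second bound for $i<N$ and the first for $i=N$. Since $\rho_{Y^+}$ is bounded on $Y$, (\ref{sum}) gives
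$$|DR^N(x_1)|\ge c\,e^{MN/2}.$$
On the other hand $|Df(x_i)|\ge ce^{-G_i}$, by the Koebe theorem. The orbit avoids $\Att$, so Lemma \ref{expand} and (\ref{sum}) give
$$|DR^N(x_1)|\ge c^N\lambda^{n_{N+1}-n_1}.$$
A weighted geometric mean of these two bounds gives $|Df^{n_N-1}(v)|\ge c\lambda_1^{n_N}$ for some $\lambda_1>1$.

Finally, let $n_N\le n<n_{N+1}$. The next step of the orbit contributes at least $ce^{-G_N}=e^{-o(n)}$. By Lemmas \ref{expand} and \ref{passive}, the remaining steps contribute at least $e^{-o(n)}\lambda^{n-n_N}$. Thus $|Df^n(v)|$ grows exponentially.
\end{proof}

\subsection{Polynomial recurrence}

\begin{prop}\label{rec}
For $\nu$-almost every good parameter in an $M$-piece, the recurrence exponent of $0$ is at most $K^2/s$.
\end{prop}

\begin{proof}
Apply Lemma \ref{small} to the tame pieces $\Delta_N$, for which $D_N\le L(N)$. By the Borel-Cantelli lemma, almost every good $t$ satisfies $d_N\le(\log N)^3$ for large $N$. By Lemma \ref{shadow}, such a parameter satisfies, for large $N$,
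\begin{equation}\label{crude}
\beta(N)\le(\log N)^7,\qquad d_b\le(\log\log N)^4\quad\text{for }1\le b\le\beta(N).
\end{equation}

Let $N$ be large, and let $\Delta_N$ be a tame piece containing a parameter that satisfies (\ref{crude}). For $b\le\beta(N)$, Lemma \ref{moduli} gives $\md(\Delta_b,\Delta_N)\ge cN/L(N)$. By (M3), throughout $\Delta_N$ we have
$$|X_b|>r_N=\tfrac12\exp(-(\log\log N)^4).$$
So the closure of the moving disk $H_t(\{|\zeta|<r_N\})$ contains no critical value of $P_N\to Y$, for any $t\in\Delta_N$. The preimages $Q_j$ of this disk in $P_N$ are conformal copies of it, and they satisfy the hypotheses of Lemma \ref{position}.

Since $w(\Delta_N)=1$, the map $\chi$ has degree one over each $Q_j$. On the boundary of $\chi^{-1}(Q_j)$, the map $X_N$ equals $\chi$ followed by a conformal map. Hence $X_N$ has degree one on each component of $\{|X_N|<r_N\}$. Applying Lemma \ref{small} to these disjoint components, we get
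$$\nu\{t\in\Delta_N:|X_N|\le N^{-\gamma}\}\le C(N^{-\gamma}/r_N)^{s/K}\,\nu(\Delta_N).$$
For $\gamma>K/s$, the sum of these bounds over all the pieces and all $N$ is finite. So almost every good $t$ has $d_N\le\gamma\log N$ for large $N$. By (\ref{green}) and the Koebe theorem, $|x_N|\ge cN^{-K\gamma}\ge cn_N^{-K\gamma}$. At all other times the orbit is outside $Y$.
\end{proof}

\section{Main theorems}

\subsection{Admissible families}

\begin{thm}\label{main}
Let $\Delta_0$ be a proper parapuzzle piece of an admissible family, and let $\nu$ be $s$-decaying on $\Lambda$. For $\nu$-almost every $t\in\Delta_0$, one of the following holds.
\begin{enumerate}
\item The orbit of $0$ enters $\Att$.
\item The principal nest is infinite, and all but finitely many of its levels are central.
\item The point $0$ is Collet-Eckmann, with recurrence exponent at most $1/s$.
\end{enumerate}
\end{thm}

\begin{proof}
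If the nest is finite, the orbit of $v$ avoids some $V^k$. Then Lemmas \ref{expand} and \ref{passive} give (1) or (3), almost surely.

Consider the parameters of Yoccoz type. By Corollary \ref{cover}, almost all of them lie in $M$-pieces. Parapuzzle pieces are nested or disjoint, so the maximal $M$-pieces are disjoint and cover the same set. A parameter of Yoccoz type in an $M$-piece returns to $Y$ infinitely often. Apply Propositions \ref{mostgood}, \ref{CE} and \ref{rec} in each maximal $M$-piece. Outside a set of measure $\eta(M)\nu(\Delta_0)$, every parameter of Yoccoz type is then Collet-Eckmann with recurrence exponent at most $(1+1/M)^2/s$. Let $M\to\infty$.
\end{proof}

\subsection{Proof of Theorems A and B}

Let $t_0\in\MM$ be at most finitely renormalizable, with all cycles repelling. If $0$ is not recurrent, then $\omega(0)$ is a hyperbolic set by Ma\~n\'e's theorem \cite{Ma}, and both conclusions hold. So assume that $0$ is recurrent. We use the following theorems of Yoccoz; see \cite{H,Mi,Sc}.

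\smallskip
\noindent(Y1) There is a graph $\Gamma$, made of an equipotential and of finitely many cycles of external rays with their repelling landing points, whose puzzle pieces shrink to points. The points of the Julia set whose orbits avoid a given neighborhood of $0$ form a hyperbolic set.

\noindent(Y2) The parameter $t_0$ has arbitrarily small neighborhoods whose boundaries meet $\MM$ only at Misiurewicz or parabolic parameters.
\smallskip

Take a critical Yoccoz piece $Z^0$, of depth $m_0$, whose boundary avoids $\Gamma$. Let $Z^i$ be its principal nest, with depths $m_i$. Then $\partial Z^i$ avoids the $(m_i-m_0)$-th preimage of $\Gamma$. The return times $m_{i+1}-m_i$ tend to infinity, because the pieces shrink and $0$ is not periodic. Once they exceed $m_0$, we have $Z^{i+1}\Subset Z^i$. The forward images of $\partial Z^{i+1}$ avoid $Z^i$.

Put $V_0=Z^{i+1}$, let $\hat V_0$ be a disk with $V_0\Subset\hat V_0\Subset Z^i$, and let $\Att$ be a neighborhood of infinity. The finitely many rays and equipotentials involved persist near $t_0$, and so does the hyperbolicity in (Y1). The family is therefore admissible over a small disk $\Lambda\ni t_0$, with $q=0$, and $t_0$ is of Yoccoz type.

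We claim that $t_0$ lies in a proper piece. Let $U\Subset\Lambda$ be a neighborhood of $t_0$ as in (Y2). Suppose that all parapuzzle pieces containing $t_0$ meet $\partial U$. By compactness, some $t\in\partial U$ belongs to all of them. The map $f_t$ has an infinite principal nest, with the same return times as $f_{t_0}$. In particular $t\in\MM$, so the critical orbit of $f_t$ accumulates on a single cycle. One point of this cycle lies in every $V^k(t)$. This bounds the return times, a contradiction. So some parapuzzle piece containing $t_0$ lies in $U$. It is simply connected by the maximum principle, applied to $h_t^{-1}(\xi_n(t))$ with a motion fixing infinity. This proves the claim.

The moving disk $V_0$ is specified by finitely many rational angles and a depth, and we may take $\Lambda$ with rational center and radius. Hence countably many admissible families and proper pieces are enough to cover all such $t_0$, each as a parameter of Yoccoz type. Theorem \ref{main} now gives Theorem A. It also gives Theorem B, since a Collet-Eckmann parameter in $\MM$ is at most finitely renormalizable and has only repelling cycles.

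\subsection{Proof of Theorem C}

Conjugate by M\"obius maps so that $c_0(t)=0$. The map $f_0$ is Collet-Eckmann and its Julia set is the sphere. By \cite{PRL}, it has arbitrarily small nice couples. That is, there are disks $V_i\Subset\hat V_i$ around the $c_i$, with the $\hat V_i$ disjoint, such that $f_0^n(\partial\VV)$ avoids $\bigcup\hat V_i$ for $n\ge1$. Choose them with closures disjoint from the postcritical set.

The points whose orbits avoid a smaller neighborhood of the critical set form a hyperbolic set. This set contains $\partial\VV$ and moves holomorphically for small $t$. After slightly shrinking the $\hat V_i$, we get an admissible family over a small disk $\Lambda$, with $\Att=\emptyset$.

Let $y(t)$ be the continuation of the preperiodic point $v(0)$. For small $\Lambda$ its orbit avoids $\overline\VV$, and $v\not\equiv y$ by hypothesis. The boundaries of the pieces of depth $1$ move holomorphically over $\Lambda$, since their orbits contain no critical point. Let $H$ extend this motion and the motion of $y$, with base point $0$. Put $\chi(t)=H_t^{-1}(v(t))$. Then $\chi$ is quasiregular near $0$, and $0$ is an isolated point of $\chi^{-1}(y(0))$. Choose a small round disk $U\Subset\Lambda$ about $0$ such that $\chi(\overline U)$ lies in a small ball and $y(0)\notin\chi(\partial U)$.

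The pieces of depth $1$ of $f_0$ which come close to $y(0)$ have large order. By (A2) and the Koebe theorem they are small, so their closures avoid $\chi(\partial U)$. Let $t$ be close to $0$ and suppose that the orbit of $v(t)$ enters $\VV(t)$. Then $\chi(t)$ lies in one of these pieces $W$. The component of $\chi^{-1}(W)$ containing $t$ is a parapuzzle piece. It is compactly contained in $U$, and it is simply connected by the maximum principle. So it is proper. There are countably many such pieces, and Theorem \ref{main} applies in each of them. If instead the orbit of $v(t)$ never enters $\VV(t)$, then $0$ is non-recurrent, and it is Collet-Eckmann by (A2).

Finally, $c_1,\dots,c_q$ land on repelling cycles without meeting a critical point, so they are Collet-Eckmann too. When all critical points are Collet-Eckmann there is no parabolic cycle, since such a cycle attracts a critical orbit. This proves Theorem C.

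\end{document}
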